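\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cG}{\mathcal G}

\title{Universal Graphs with $n\ln n+O(n)$ Edges\\ for Trees and Outerplanar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chung and Graham asked how few edges an $n$-vertex graph can have if it contains every $n$-vertex tree. At least $n\ln n-O(n)$ edges are necessary. We prove that $n\ln n+O(n)$ suffice, which determines the answer up to the linear term. The same bound holds for outerplanar graphs and, for every fixed $t$, for $K_{2,t}$-minor-free graphs. Among the minor-closed classes that contain all forests, we characterize those for which it holds; all others need $2n\ln n-O(n)$ edges.

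The classical constructions place a subtree on a consecutive range of the host and join its separator vertices to the whole range. We keep next to a vertex only the light pieces that hang from it, and move everything heavy elsewhere. The edges broken by the moves are so few that their repair is paid for by the sizes of the moved parts. What stays behind behaves like a forest of stars, and we pack it at all scales with no loss in the leading constant.
\end{abstract}

\section{Introduction}

A graph $H$ is \emph{universal} for a family of graphs if every member of the family is isomorphic to a subgraph of $H$. We call $H$ the \emph{host}, and its vertices \emph{positions}. For a class $\cG$, let $s_{\cG}(n)$ be the least number of edges in a host with exactly $n$ positions that is universal for the $n$-vertex graphs in $\cG$. For trees we write $s(n)$. Since the host has no spare positions, every embedding is spanning.

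The basic obstruction comes from stars. A tree may contain $k$ disjoint stars with about $n/k$ vertices each, for any $k$. The degrees of the host must therefore dominate the sequence $n,n/2,n/3,\dots$, whose sum is about $n\ln n$. The question is whether anything else costs a comparable number of edges.

\subsection{Previous Work}

Chung and Graham~\cite{CG78,CG83} introduced the problem, proved $s(n)\ge\frac12n\ln n-O(n)$, and gave a construction with $O(n\log n)$ edges. Gy\H{o}ri, Li, Salia and Tompkins~\cite{GLST} raised the lower bound to $n\ln n-O(n)$. The constant in the upper bound was later brought to $14/(5\ln2)\approx4.04$, and then to $19/(6\ln 3)\approx2.88$ by Becker, Panagiotou and Pasch~\cite{BPP26}, who also survey the earlier bounds. A preprint of this month~\cite{U26} gives a further construction for trees, based on vertex separators.\footnote{We have seen only an excerpt of~\cite{U26}, which does not include its number of edges. We therefore claim no priority for the leading constant in the case of trees. By the lower bound, no construction can have more than $O(n)$ edges fewer than ours.}

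For graphs of treewidth $w$, the bounds of~\cite{BPP26} are $wn\ln(n/w)-O(wn)$ from below and $\frac{19}{6\ln3}(w+1)n\ln(n/w)+O(wn)$ from above. For outerplanar graphs this gives about $8.65\,n\ln n$ edges, against the lower bound $n\ln n-O(n)$ inherited from trees. Every proper minor-closed class has hosts, even induced-universal ones, with $n^{1+o(1)}$ vertices and edges~\cite{DGJMMW26}.

\subsection{Our Contribution}

We show that stars account for all but a linear number of edges, and not only for trees.

\begin{theorem}\label{thm:main}
For every $t\ge2$ and every $n$ there is a graph with $n$ vertices and at most $n\ln n+O_t(n)$ edges that contains every $K_{2,t}$-minor-free graph on $n$ vertices as a subgraph.
\end{theorem}

Forests have no $K_{2,2}$ minor and outerplanar graphs have no $K_{2,3}$ minor. Together with the lower bound, this answers the question of Chung and Graham up to the linear term.

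\begin{corollary}\label{cor:trees}
We have $s(n)=n\ln n\pm O(n)$, and the same estimate holds for outerplanar graphs.
\end{corollary}

Excluding $K_{2,t}$ is essentially the only way to reach this bound in a minor-closed class.

\begin{corollary}\label{cor:dichotomy}
Let $\cG$ be a minor-closed class that contains all forests. If, for some $k$ and $t$, the disjoint union of $k$ copies of $K_{2,t}$ is not in $\cG$, then $s_{\cG}(n)=n\ln n\pm O_{\cG}(n)$. Otherwise $s_{\cG}(n)\ge2n\ln n-O(n)$.
\end{corollary}

The construction is deterministic. We have made no attempt to optimize the linear term, and its constant is enormous.

\paragraph{What is new.} The hosts of~\cite{CG83,BPP26} follow a fixed complete tree. The guest graph is split at separator vertices, each part receives a consecutive range, and a separator goes to a position adjacent to the whole range. Thus a vertex is charged for everything that lies below it. Rotbart~\cite{Rot26} met a similar obstacle in adjacency labeling for bounded treewidth, and overcame it by abandoning contiguity: heavy subtrees are moved out, the damage is repaired, and the repair is charged to the moved subtrees. We carry this idea over from counting label bits to counting edges. We also borrow his device of sorting the moved objects by rounded size into separate areas. Two further ingredients are needed here. One is a system of neighborhoods that is tight for stars of every size and local at every scale. The other is a logarithmic bound on edge cuts in $K_{2,t}$-minor-free graphs.

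\subsection{Our Methods}

We first cut a few edges, so that every remaining component is either small or consists of a \emph{center} with small \emph{pieces} hanging from it (Section~\ref{sec:prelim}). A center need only be adjacent to the positions that hold its own pieces. These sets are disjoint for different centers, exactly as in a forest of stars.

Centers are placed on \emph{hubs}. Suppose that $r-1$ hubs own equal shares of some positions. If a new hub takes a $1/r$ fraction of each share, the $r$ shares are again equal. If each hub is joined to its initial share, the total cost is a harmonic sum. This is the rule behind jump consistent hashing~\cite{LV14}. Restarting the harmonic sum at each level of a recursion would cost $\Theta(n)$ edges per level. We therefore run a single process through all scales, in which each new hub takes its share from a region of matching size (Section~\ref{sec:host}).

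The embedding is recursive (Section~\ref{sec:embed}). Components of nearly equal size are collected into batches, and each batch fills one region. The ends of the cut edges are \emph{marked} and steered to a small clique, in the manner of Bhatt, Chung, Leighton and Rosenberg~\cite{BCLR89}. All rounding errors go to a \emph{reserve}. The reserve is polynomially smaller than its region, so it can afford a wasteful host. Two auxiliary lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm. Fix $t\ge2$; implicit constants may depend on $t$. Graphs without a $K_{2,t}$ minor have treewidth at most some $w=w(t)$~\cite{RS86}. A graph of treewidth at most $w$ on at most $m$ vertices has at most $wm$ edges. It also has a vertex order in which every prefix contains only $O(\log m)$ vertices with a neighbor outside the prefix~\cite{Bod98}. An embedding \emph{onto} a set of positions is a bijection to this set that maps edges to edges. Throughout,
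\[
\gamma=\frac1{2000}\qquad\text{and}\qquad\beta=\frac\gamma2 .
\]

\subsection{Lower Bounds}

The lower bounds are known in essence~\cite{GLST,BPP26}. We include the short argument.

\begin{lemma}\label{lem:lower}
Let $c\in\{1,2\}$. If $H$ contains $k$ disjoint copies of $K_{c,\lfloor n/k\rfloor-c}$ for every $k\le n/(c+1)$, then $H$ has at least $cn\ln n-O(n)$ edges.
\end{lemma}
\begin{proof}
Repeatedly delete a vertex of maximum degree. After fewer than $ck$ deletions, one of the $k$ copies has lost fewer than $c$ vertices, so it still has a vertex of degree at least $\lfloor n/k\rfloor-2c+1$. Hence each of the deletions numbered $c(k-1)+1,\dots,ck$ removes at least $n/k-2c$ edges. Now sum over $k$.
\end{proof}

\subsection{Clusters}

\begin{lemma}[cutting]\label{lem:cut}
Let $G$ be a $K_{2,t}$-minor-free graph on at most $m$ vertices, let $M\subseteq V(G)$, and let $1\le a\le m$. There are a vertex set $S\supseteq M$ and a set $E^*$ of $O((|M|+m/a)\log m)$ edges such that
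\begin{enumerate}[label=(\alph*)]
\item every component of $G-E^*$ contains at most one vertex of $S$;
\item every component of $G-E^*-S$ has at most $a$ vertices, of which $O(\log m)$ are ends of edges of $E^*$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof idea.} A tree decomposition gives a set $S$ whose removal leaves small components with few neighbors. Any two vertices of a $K_{2,t}$-minor-free graph can be separated by deleting $O(\log m)$ edges: take a small vertex cut, absorb its larger side, and repeat. We use this to separate the vertices of $S$ from one another. See Appendix~\ref{app:cut}.\hfill$\square$

\medskip
The components of $G-E^*$ are the \emph{clusters}. The vertex of $S$ in a cluster, if there is one, is its \emph{center}. The components left after removing the center are the \emph{pieces} of the cluster, and their total number of vertices is its \emph{weight}. Every cluster with more than $a$ vertices has a center.

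\subsection{A Flexible Host}

The next lemma provides the reserve. Its host works on whichever positions the rest of the embedding leaves unused, as long as these include a fixed set $Y$.

\begin{lemma}[reserve]\label{lem:reserve}
Let $m$ be large, and let $P\subseteq Y\subseteq X$ be sets with $|P|\ge m^{0.08}$, $|Y|\ge m^{1-\beta}/3$ and $|X|\le m^{1-0.9\beta}$. There is a graph on $X$ with at most $m^{1-\beta/2}$ edges and the following property. Let $Y\subseteq X'\subseteq X$, and let $G$ be a graph of treewidth at most $w$ with $|X'|$ vertices, at most $m^{0.07}$ of them marked. Then $G$ embeds onto $X'$ with all marked vertices in $P$.
\end{lemma}

\noindent\emph{Proof idea.} The host is the closure of a binary tree with $O(\log m)$ positions of $Y$ at each inner node. We split $G$ recursively, as in~\cite{BCLR89}, matching the available positions exactly and dividing the marks in proportion. See Appendix~\ref{app:reserve}.\hfill$\square$

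\section{The Host}\label{sec:host}

Let $m_*$ be a constant, large enough in terms of $t$ for all estimates below. If $n\le m_*^3$ we take the complete graph, so assume $n>m_*^3$.

\subsection{Regions}

The positions are organized in a complete binary tree of \emph{regions}. Every region of depth $j$ has $m_j$ positions, and the root consists of all $m_0=n$ positions. If $m_j\ge m_*$, choose an integer $b_j\in[m_j^{1-\beta},m_j^{1-\beta}+2]$ with $m_j-b_j$ even. A region of depth $j$ is then the disjoint union of its \emph{bag}, of $b_j$ positions, and two regions of depth $j+1$.

We have $m_j/3\le m_{j+1}\le m_j/2$. By summing a geometric series, the bags of depths $j,\dots,i$ inside a region of depth $j$ have $O(m_jm_i^{-\beta})$ positions in total. In particular,
\begin{equation}\label{eq:sizes}
m_j/2\le2^{i-j}m_i\le m_j\qquad(i\ge j).
\end{equation}
For $m_*\le x\le n$, let $d(x)$ be the least depth with $m_{d(x)}\le x$, so that $x/3<m_{d(x)}\le x$. A region of depth $j$ has \emph{measure} $2^{-j}$, and measure is additive over disjoint regions.

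If $m_j\ge m_*^2$, the bag is divided into three parts: the \emph{hubs}, defined below; the \emph{buffer}, of $\lfloor b_j/2\rfloor$ positions; and the \emph{core}, which is the rest. There will be fewer than $m_j^{0.02}$ hubs in a bag, so the core has at least $b_j/3$ positions. We designate $\lceil m_j^{0.08}\rceil$ positions of the core as \emph{ports}.

Every region with at most $m_*^3$ positions is made a clique. The larger regions are called \emph{active}.

\subsection{Hubs and Cells}\label{sec:hubs}

Let $K_j=\lceil m_j^\gamma\rceil$, so that $K_{j+1}\le K_j<2K_{j+1}$. Let $j_0$ be the largest depth with $m_{j_0}\ge4n^{0.99}K_{j_0}$. Then $j_0\ge1$, and by maximality
\begin{equation}\label{eq:j0}
4n^{0.99}\le m_{j_0}/K_{j_0}<12n^{0.99}.
\end{equation}

Hubs are created at \emph{times} $(j,r)$, in lexicographic order. While the first coordinate is $j$, the \emph{granules} are the regions of depth $d(m_j^{0.995})$, and each granule is owned by one hub. When $j$ increases, each new granule inherits the owner of the old granule that contains it.
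\begin{enumerate}[label=(H\arabic*)]
\item At time $(j_0,K_{j_0})$, every region of depth $j_0$ gets $K_{j_0}$ hubs. They divide its granules among themselves as evenly as possible.
\item Let $j\ge j_0$ with $m_j\ge m_*^2$, and let $K_j<r\le2K_{j+1}$. At time $(j,r)$, every region of depth $j$ gets one new hub. List the granules of the region so that those with the same owner are consecutive. The new hub takes over every $r$-th granule of the list.
\end{enumerate}
A hub lies in the bag of its region, and it is joined to all positions of the granules that it receives when it is created. Its \emph{cell} at a time $\tau$ is the set of granules that it owns just after $\tau$. Cells only shrink, so a hub is adjacent to its entire cell at every time.

\begin{lemma}[equal cells]\label{lem:cells}
Let $Q$ be a region of depth $J\ge j_0$, let $\tau=(i,r)$ be a time with $i\ge J$, and put $\kappa=2^{i-J}r$. The number of hubs created inside $Q$ up to time $\tau$ is $\kappa$ if $J=j_0$, and $\kappa-K_J$ otherwise. The cell of each of them at time $\tau$ has measure
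\[
\bigl(1\pm2\kappa^2m_J^{-0.005}\bigr)\,2^{-i}/r .
\]
\end{lemma}
\begin{proof}
Rule (H2) creates $\sum_{l=J}^{i-1}2^{l-J}(2K_{l+1}-K_l)+2^{i-J}(r-K_i)=\kappa-K_J$ hubs inside $Q$, and (H1) adds $K_J$ more if $J=j_0$.

Call $2^{-j}/r'$ the nominal measure at time $(j,r')$. Passing to a time $(j,r')$ from the previous one multiplies the nominal measure by $1-1/r'$. This also holds at the first time of a new depth, since $2^{-(j-1)}/(2K_j)=2^{-j}/K_j$. A hub is created with the nominal measure, up to one granule. At each later time $(j,r')$, it loses a $1/r'$ fraction of its granules in every region of depth $j$, up to one granule per region. Thus its total error is at most one granule for each hub created inside $Q$, which is at most $\kappa$ granules. By~\eqref{eq:sizes}, each of these has measure at most $2\cdot2^{-J}m_J^{-0.005}$. The nominal measure at time $\tau$ is $2^{-J}/\kappa$, and the claim follows.
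\end{proof}

\subsection{Reserves and Links}\label{sec:reserves}

Let $R$ be an active region of depth $j$ with $m=m_j$ positions. Table~\ref{tab:scales} names the regions inside $R$ that we use. Put $u=\lceil\gamma\log m\rceil$. A depth $i\ge j_0$ is \emph{relevant} if $m^{0.95}\le m_i\le m^{0.991}$. For such $i$, let
\[
J(i)=\max\{j_0,\,i-u\},
\]
and call the regions of depth $J(i)$ inside $R$ \emph{areas}. By~\eqref{eq:sizes}, $m_{J(i)}\le4m^{0.9915}$, so areas lie deeper than sectors.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\hline
name & depth & size & purpose\\
\hline
sector & $j^*=d(m^{0.995})$ & $m_{j^*}$ & is tiled by areas and bins\\
area & $J(i)$ & at most $4m^{0.9915}$ & holds large clusters of nearly equal weight\\
bin & $j'=d(m^{0.96})$ & $m'=m_{j'}$ & holds small clusters\\
atom & $j''=d(m^{0.94})$ & $m''=m_{j''}$ & holds pieces of one large cluster\\
\hline
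\end{tabular}
\caption{The regions used inside an active region with $m$ positions.}\label{tab:scales}
\end{table}

Up to a relevant depth, the granules have at least $m^{0.945}/3>m''$ positions. Hence each atom lies in a single granule and has a well-defined owner, and we regard cells as sets of atoms. If $i$ is relevant, then Lemma~\ref{lem:cells}, applied to an area of depth $J(i)$ at a time with first coordinate at most $i$, has $\kappa\le8m^{2\gamma}$. Its relative error is therefore
\begin{equation}\label{eq:error}
O(m^{4\gamma-0.95\cdot0.005})\le m^{-\gamma}.
\end{equation}

An atom is \emph{stray} if, for some relevant $i$ with $J(i)>j_0$, its owner just before the hubs of depth $i$ are created has depth less than $J(i)$. Stray atoms are rare. Indeed, fix such an $i$ and an area of depth $J=i-u$. Apply Lemma~\ref{lem:cells} at time $(i-1,2K_i)$, where $\kappa=2^uK_i$. The fraction of the atoms of the area that are not owned by hubs inside it is at most
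\[
m^{-\gamma}+\frac{K_J}{2^uK_i}=O(m^{-0.99\gamma}),
\]
because $K_J/K_i=O(m^{\gamma^2})$. There are $O(\log m)$ relevant depths, so at most an $m^{-\beta}$ fraction of the atoms are stray.

The \emph{reserve} $X(R)$ consists of the stray atoms and of all bags of depths $j,\dots,j''$ inside $R$. Thus
\begin{equation}\label{eq:reserve}
|X(R)|=O\bigl(m\,(m'')^{-\beta}\bigr)\le m^{1-0.9\beta}.
\end{equation}
We add two sets of edges for every active region $R$.
\begin{enumerate}[label=(R\arabic*)]
\item On $X(R)$ we put the graph of Lemma~\ref{lem:reserve}, where $Y$ is the core of $R$ and $P$ is its set of ports.
\item The \emph{links} of $R$ are the ports and hubs of all regions inside $R$, including $R$, that have at least $m^{0.85}$ positions. We make the links a clique.
\end{enumerate}
There are at most $2m^{0.15}$ regions in (R2), so there are at most $4m^{0.23}$ links.

\subsection{Top Hubs}\label{sec:top}

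The hubs of Section~\ref{sec:hubs} serve clusters with at most $n^{0.99}$ vertices. For larger ones, the bag of the root contains $k_0=\lceil n^{0.01}\rceil$ \emph{top hubs}, numbered from $1$. They count as hubs in (R2). In this subsection, sectors and atoms are those of the root. Each sector has $N=2^{j''-j^*}\ge n^{0.055}/6$ atoms.

In each sector we run a separate ownership process. Top hub $1$ takes all atoms. For $r=2,\dots,k_0$, top hub $r$ takes every $r$-th atom of a list sorted by current owner. A top hub is joined to all positions of the atoms that it receives. As in the proof of Lemma~\ref{lem:cells}, after step $r$ each of the first $r$ top hubs owns
\begin{equation}\label{eq:top}
N/r\pm k_0=(1\pm n^{-0.03})\,N/r
\end{equation}
atoms of each sector.

Finally, let $z$ be the size of the buffer of an atom, and put $g=2^{j''}z/10$. By~\eqref{eq:sizes}, $g=\Omega(n(m'')^{-\beta})$. Hence $g\ge n^{0.99}$ and $\lceil n/g\rceil\le k_0$, and by~\eqref{eq:reserve} the reserve of the root has $O(g)$ positions. We join the first $\lceil n/g\rceil$ top hubs to this entire reserve.

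\begin{lemma}[size]\label{lem:size}
The host has at most $n\ln n+O(n)$ edges.
\end{lemma}
\begin{proof}
The cliques on the small regions have $O(n)$ edges. Rules (R1) and (R2) add at most $2m_j^{1-\beta/2}$ edges per active region of depth $j$. Their total is at most $2n\sum_jm_j^{-\beta/2}=O(n)$. The edges from top hubs to the reserve of the root number $O(n)$. Apart from these, top hub $r$ is joined to at most $n/r$ positions, which gives $n\ln k_0+O(n)=0.01\,n\ln n+O(n)$ edges.

The hubs of (H1) contribute at most $n$ edges. The hubs created at a time $(j,r)$ of (H2) contribute at most $n/r$ edges together. If $j_1$ is the last depth with hubs, then (H2) contributes at most
\[
n\sum_{j=j_0}^{j_1}\ln\frac{2K_{j+1}}{K_j}
= n\ln\frac{2^{j_1+1-j_0}K_{j_1+1}}{K_{j_0}}
\le n\ln\frac{m_{j_0}}{K_{j_0}}
\le0.99\,n\ln n+O(n),
\]
by~\eqref{eq:sizes} and~\eqref{eq:j0}.
\end{proof}

\section{The Embedding}\label{sec:embed}

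\subsection{Graphs with Small Components}

The \emph{terminals} of a region $R$ with $m$ positions are its own ports, together with the hubs of the regions inside $R$ that have at least $m^{0.95}$ positions. If $R$ is active, then its terminals, and those of its bins and atoms, are links of $R$.

\begin{proposition}\label{prop:embed}
Let $R$ be a region with $m\ge m_*^2$ positions, and let $B$ be a subset of its buffer. Let $G$ be a $K_{2,t}$-minor-free graph on $m-|B|$ vertices in which every component has at most $m^{0.99}$ vertices. Let $M$ be a set of at most $m^{0.04}$ vertices of $G$. Then $G$ embeds onto $R\setminus B$ so that $M$ is mapped to terminals of $R$.
\end{proposition}
\begin{proof}
We use induction on $m$. If $R$ is a clique, we map $M$ to ports and the other vertices arbitrarily. So let $R$ be active, of depth $j$, with the notation of Section~\ref{sec:reserves}.

\paragraph{Step 1: cutting.} Apply Lemma~\ref{lem:cut} to $G$ and $M$ with $a=(m'')^{0.99}$, so that $m^{0.9306}/3\le a\le m^{0.9306}$. Call a vertex \emph{marked} if it lies in $M$ or is an end of an edge of $E^*$. There are $O((m^{0.04}+m/a)\log m)\le m^{0.07}$ marked vertices. Every vertex of $M$ is a center.

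A cluster is \emph{small} if it has at most $(m')^{0.99}$ vertices, and \emph{large} otherwise. A large cluster has a center, and its weight lies between $m^{0.95}$ and $m^{0.99}$. We \emph{set aside} two kinds of clusters, which will go to the reserve:
\begin{itemize}
\item the clusters $C$ with more than $m^{-0.925}|C|$ marked vertices, which have at most $m^{0.995}$ vertices in total;
\item the small clusters that meet $M$, which have at most $m^{0.04+0.9504}$ vertices in total.
\end{itemize}

\paragraph{Step 2: forming batches.} Let $z'$ be the size of the buffer of a bin. We group the remaining small clusters greedily, closing a \emph{batch} as soon as it has at least $m'-z'$ vertices. Since $(m')^{0.99}\le z'$, a batch has at most $m'$ vertices. It is intended for a bin. Fewer than $m'$ vertices are left over.

Let $z$ be the size of the buffer of an atom, and let $f=m''-z/2$ be the load at which we aim for each atom. Note that $z\ge m''\,m^{-0.47\gamma}/3$. For a time $\tau=(i,r)$, put
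\[
\ell_\tau=2^{j''-i}f/r .
\]
This quantity decreases with time. By~\eqref{eq:sizes}, $m_i/(4r)\le\ell_\tau\le m_i/r$ when $i\le j''$.

The \emph{class} of a large cluster of weight $W$ is the last time $\tau=(i,r)$ with $\ell_\tau\ge W$. It exists, because at the first time $\ell_\tau\ge n^{0.99}$ by~\eqref{eq:j0}. Also $i<j''$, because $W>f$. Comparing with the next time gives
\begin{equation}\label{eq:class}
(1-2/K_i)\,\ell_\tau\le W\le\ell_\tau .
\end{equation}
Hence $W\le m_i\le16K_iW$, which implies $m^{0.95}\le m_i\le m^{0.991}$. So $i$ is relevant.

Let $k_\tau$ be the number of hubs created up to time $\tau$ inside one area of depth $J=J(i)$. We group the remaining clusters of class $\tau$ into batches of exactly $k_\tau$ clusters, each intended for such an area. By Lemma~\ref{lem:cells}, a batch has weight at most $k_\tau\ell_\tau\le2^{j''-J}m''$. Its centers are as many as the $k_\tau$ hubs, which lie outside the atoms. So a batch has at most $m_J$ vertices, and for the same reason at most $m_J\le4m^{0.9915}$ vertices of the class are left over. There are $O(m^\gamma\log m)$ classes.

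We set aside all leftovers. In total, at most $2m^{0.995}\le b_j/2$ vertices have been set aside so far.

\paragraph{Step 3: tiling the sectors.} Since $|B|\le b_j/2$, the batches contain at least
\begin{equation}\label{eq:enough}
m-b_j\ge2^{j^*-j}m_{j^*}
\end{equation}
vertices. A batch intended for a region of depth $J$ has at most $m_J\le2^{j^*-J}m_{j^*}$ vertices. Therefore the measures of the intended regions add up to at least $2^{-j}$, the measure of $R$.

Go through the batches in order of nondecreasing depth. Give each one the leftmost region of its depth that is disjoint from those already given out. All measures are powers of two, so this continues until the chosen regions contain every atom of $R$. We then stop and set aside all remaining batches.

\paragraph{Step 4: filling bins and areas.} A batch of small clusters has at most $m^{-0.925}m'\le(m')^{0.04}$ marked vertices. By induction, it embeds onto its bin minus part of the buffer, with its marked vertices on terminals of the bin.

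For large clusters we use the following observation.
\begin{quote}
$(\ast)$ Suppose that a cluster of weight $W$ is given $q$ atoms, that $|W/q-f|\le z/4$, and that the cluster has at most $m^{0.03}q$ marked vertices. Then its pieces embed into these atoms so that only buffer positions stay unused, and their marked vertices lie on terminals of the atoms.
\end{quote}
To prove $(\ast)$, deal the pieces that contain marked vertices to the atoms cyclically, in order of decreasing size. Then do the same with the other pieces. Each atom receives $W/q\pm2a$ vertices, which is between $m''-z$ and $m''$ since $2a\le z/4$. It receives at most $m^{0.03}+1$ pieces with marked vertices. By Lemma~\ref{lem:cut}(b), it thus receives $O(m^{0.03}\log m)\le(m'')^{0.04}$ marked vertices. Every piece has at most $(m'')^{0.99}$ vertices, so the induction hypothesis applies to each atom. This proves $(\ast)$.

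Now take a batch of class $\tau=(i,r)$ and its area. Map the $k_\tau$ centers bijectively to the hubs created in the area up to time $\tau$. Give each cluster the cell of its hub at time $\tau$. These cells are disjoint, and by Lemma~\ref{lem:cells} and~\eqref{eq:error} each has $q=(1\pm m^{-\gamma})\ell_\tau/f$ atoms. Since $K_i\ge m^{0.95\gamma}$, inequality~\eqref{eq:class} gives
\[
W/q=\bigl(1\pm O(m^{-0.95\gamma})\bigr)f ,
\]
which is within $z/4$ of $f$. The cluster was not set aside in Step~1, so it has at most $m^{-0.925}(m''q+1)\le m^{0.03}q$ marked vertices. We embed its pieces by $(\ast)$. All edges from the center to its pieces are present, since a hub is adjacent to its cell.

Any atom of the area that lies in none of these cells is stray. Indeed, its owner has depth less than $J(i)$. This forces $J(i)>j_0$, and the atom had the same owner before the hubs of depth $i$ were created.

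\paragraph{Step 5: the reserve and the repair.} Let $X'$ be the set of positions of $R\setminus B$ that are still unused. Each of them lies in a stray atom or in a bag of depth at most $j''$, so $X'\subseteq X(R)$. The core of $R$ has not been touched, so it lies in $X'$. The clusters set aside have exactly $|X'|$ vertices, because $G$ has $|R\setminus B|$ vertices. By Lemma~\ref{lem:reserve}, they embed onto $X'$ with their marked vertices on ports of $R$.

This embeds $G-E^*$. Every marked vertex lies on a port of $R$, on a hub of depth at most some relevant $i$, or on a terminal of a bin or an atom. All these positions are links of $R$. The links form a clique, so the edges of $E^*$ are present as well.

Finally, a vertex of $M$ either was set aside or is the center of a large cluster placed in an area. It therefore lies on a port of $R$ or on a hub of a region with at least $m^{0.95}$ positions. In both cases it lies on a terminal of $R$.
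\end{proof}

\subsection{Arbitrary Graphs}

At the root, a few clusters may be too large to be batched. We handle them with the top hubs, by writing their weights as a convex combination of equal shares.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:size}, it suffices to embed an arbitrary $K_{2,t}$-minor-free graph $G$ on $n$ vertices onto the host. We follow the proof of Proposition~\ref{prop:embed}, with $R$ the root and $M=B=\emptyset$.

Cut $G$ as in Step~1. Call a cluster \emph{huge} if it has more than $n^{0.99}$ vertices; there are fewer than $k_0$ huge clusters. Apply the rest of Step~1 and Step~2 to the other clusters only. We reserve some number $s$ of the $2^{j^*}$ sectors for the huge clusters, depending on their total weight $W^*$. Recall that a sector has $N$ atoms.
\begin{enumerate}[label=(\roman*)]
\item If $W^*<n^{0.996}$, set all huge clusters aside and let $s=0$.
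\item If $n^{0.996}\le W^*\le2^{j''}f$, keep them all and let $s=\lceil W^*/(Nf)\rceil$. Then $n^{0.001}\le s\le2^{j^*}$.
\item If $W^*>2^{j''}f$, let $s=2^{j^*}$. Keep whole huge clusters, one at a time, while their total weight stays at most $2^{j''}f$. From the first cluster that does not fit, keep the center and add pieces while they fit. If the kept part of this \emph{trimmed} cluster has weight less than $g$, do not keep it after all. Set aside everything not kept, including all batches.
\end{enumerate}

In cases (ii) and (iii), let $W_1\ge\dots\ge W_k$ be the kept weights. Let $W$ be their sum, and put $W_{k+1}=0$ and $f'=W/(sN)$. In case (ii) we have $f(1-1/s)\le f'\le f$. In case (iii) we have $W\ge2^{j''}f-a-g$, so $f-z/10-a\le f'\le f$. In both cases $|f'-f|\le z/8$.

Map the center of the $h$-th kept cluster to top hub $h$. The numbers
\[
\lambda_r=r(W_r-W_{r+1})/W\qquad(1\le r\le k)
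\]
are nonnegative and sum to $1$. For each atom of the $s$ reserved sectors and each $r$, give a $\lambda_r$ fraction of the atom to its owner after step $r$ of Section~\ref{sec:top}. By~\eqref{eq:top}, top hub $h$ receives in total
\[
(1\pm n^{-0.03})\sum_{r\ge h}\lambda_r\frac{sN}{r}=(1\pm n^{-0.03})\frac{W_h}{f'}
\]
atoms. By the integrality of bipartite flows, we can give each atom entirely to one of the hubs that received a positive fraction of it, while changing each total by less than one.

Let $q_h$ be the resulting number of atoms of hub $h$. Since $W_h/f'\ge n^{0.05}/2$, we get $W_h/q_h=(1\pm O(n^{-0.03}))f'$, which is within $z/4$ of $f$. Moreover, the number of marked vertices is at most $n^{0.07}\le n^{0.03}q_h$. So $(\ast)$ embeds the kept pieces, and each center is adjacent to its atoms.

In case (iii) no sector remains. In cases (i) and (ii), the huge clusters have at most $s\,m_{j^*}+n^{0.996}+k_0$ vertices, and at most $2n^{0.995}$ other vertices have been set aside. The batches therefore contain at least $n-b_0-s\,m_{j^*}\ge(2^{j^*}-s)m_{j^*}$ vertices. With this in place of~\eqref{eq:enough}, Steps 3 and 4 fill the other $2^{j^*}-s$ sectors.

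Step~5 now places everything that was set aside and restores $E^*$, since top hubs are links of the root. The only edges not yet accounted for join the center of the trimmed cluster to its pieces in the reserve. This cluster has kept weight at least $g$, so its index $h$ is at most $n/g$. Hence top hub $h$ is adjacent to the entire reserve.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:trees} and~\ref{cor:dichotomy}]
Every forest of stars on at most $n$ vertices is contained in an $n$-vertex tree. So Lemma~\ref{lem:lower} with $c=1$ gives the lower bound $n\ln n-O(n)$ for trees and for every class that contains them. With Theorem~\ref{thm:main}, this proves Corollary~\ref{cor:trees}.

Suppose that $\cG$ omits the disjoint union of $k$ copies of $K_{2,t}$, where we may assume $t\ge2$. Planar minors have the Erd\H{o}s--P\'osa property~\cite{RS86}: there is a constant $c=c(k,t)$ such that every graph without $k$ disjoint $K_{2,t}$ minors has a set of at most $c$ vertices whose deletion leaves no $K_{2,t}$ minor. So it suffices to add $c$ dominating positions to the host of Theorem~\ref{thm:main} for $n-c$ vertices.

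If $\cG$ omits no such union, then it contains all of them, also with isolated vertices added. Lemma~\ref{lem:lower} with $c=2$ then applies.
\end{proof}

\section{Concluding Remarks}

For trees and outerplanar graphs, only the linear term of the number of edges remains undetermined. Our construction says nothing useful about it.

The next case is treewidth $2$, where Corollary~\ref{cor:dichotomy} gives the lower bound $2n\ln n-O(n)$. The exclusion of $K_{2,t}$ enters our proof only through bounded treewidth and Lemma~\ref{lem:cut}, which makes every piece hang from a single center. In a series-parallel graph, many pieces can hang from the same two centers. The cells of two hubs must then overlap in a prescribed way, and we do not know whether this can be arranged at no cost in the leading constant. It remains open whether that constant is $w$ for graphs of treewidth $w\ge2$, and what it is for planar graphs.

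\appendix

\section{Proof of Lemma~\ref{lem:cut}}\label{app:cut}

\begin{lemma}[edge cuts]\label{lem:edgecut}
In a $K_{2,t}$-minor-free graph on at most $m$ vertices, any two distinct vertices can be separated by deleting at most $1+t^2(\log m+1)$ edges.
\end{lemma}
\begin{proof}
We may assume that the graph is connected. We maintain a partition of its vertices into $U$, $U'$ and $Y$. The sets $U$ and $U'$ induce connected subgraphs, and each has at most $t$ vertices with a neighbor in $Y$. Initially $U$ and $U'$ are the two given vertices.

Suppose $Y\ne\emptyset$. Consider the paths inside $Y$ from a neighbor of $U$ to a neighbor of $U'$, single vertices included. No $t$ of them are disjoint, since together with $U$ and $U'$ they would form a $K_{2,t}$ minor. By Menger's theorem, some inclusion-minimal set $Z\subseteq Y$ with $|Z|<t$ meets them all.

Let $A$ and $A'$ be the unions of the components of $Y\setminus Z$ that have a neighbor in $U$ and in $U'$, respectively. They are disjoint, and by symmetry we may assume $|A'|\le|Y|/2$. Move all of $Y\setminus A'$ into $U$.

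The new $U$ is connected. By minimality, each vertex of $Z$ is joined to the old $U$ directly or through $A$. Every component of $Y\setminus Z$ outside $A\cup A'$ has a neighbor in $Z$, since the graph is connected. The only vertices of the new $U$ with a neighbor in the new $Y=A'$ lie in $Z$, so the invariant is kept. Every new edge between $U$ and $U'$ joins $Z$ to one of at most $t$ vertices of $U'$, so there are at most $t^2$ of them.

After at most $\log m+1$ rounds, $Y$ is empty. The edges between $U$ and $U'$ then form the required cut.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
We choose $S$ by a standard procedure (see, e.g.,~\cite{FLMS12}). Take a rooted tree decomposition of $G$ of width at most $w$. As long as possible, select a lowest node such that the bags of its subtree contain more than $a$ vertices not yet crossed out, and cross out all these vertices. This selects at most $m/a$ nodes, and deleting their bags from $G$ leaves components with at most $a$ vertices. For each vertex of $M$, also select a node whose bag contains it. Finally, close the selection under lowest common ancestors, which at most doubles its size.

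Let $S$ be the union of the selected bags, so that $M\subseteq S$ and $|S|=O(|M|+m/a)$. Each component of the tree minus the selected nodes is adjacent to at most two selected nodes. Hence each component $C$ of $G-S$ has at most $a$ vertices and $|N(C)|\le2(w+1)$.

Call $C$ \emph{shared} if $|N(C)|\ge2$, and assign to it a pair of its neighbors. No pair is assigned $t$ times, since $G$ has no $K_{2,t}$ minor. The assigned pairs are the edges of a minor of $G$ on the vertex set $S$, so there are at most $w|S|$ of them. Thus there are $O(|S|)$ shared components.

Let $E^*$ contain the at most $w|S|$ edges inside $S$. For each shared component $C$ and each pair of vertices in $N(C)$, add to $E^*$ a cut from Lemma~\ref{lem:edgecut} that separates the pair in $G[C\cup N(C)]$. This adds $O(\log m)$ edges for each $C$, so $|E^*|=O((|M|+m/a)\log m)$.

A path between two vertices of $S$ with no inner vertex in $S$ either is an edge inside $S$ or runs through one shared component. In both cases it meets $E^*$, which proves (a). Every component of $G-E^*-S$ lies in some component $C$ of $G-S$, and only the $O(\log m)$ edges added for $C$ have an end in $C$. This proves (b).
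\end{proof}

\section{Proof of Lemma~\ref{lem:reserve}}\label{app:reserve}

Let $\omega=O(\log m)$ be such that every graph of treewidth at most $w$ on at most $m$ vertices has a vertex order in which each prefix has at most $\omega$ vertices with a neighbor outside it. Put
\[
p=2\omega+2,\qquad h=\lfloor(1-1.2\beta)\log m\rfloor,\qquad h_0=\lceil0.075\log m\rceil .
\]

\paragraph{The host.} Take a complete binary tree of height $h$, and give each inner node $2p$ positions of $Y$. Use positions of $P$ for the nodes of depth less than $h_0$. This is possible because $2^{h_0}\cdot2p\le m^{0.08}$ and $2^h\cdot2p\le|Y|$. Spread the other positions of $X$ as evenly as possible over the leaves, so that each leaf gets $O(m^{0.3\beta})$ of them.

Join two positions if their nodes are equal or one is an ancestor of the other. The number of edges is $O(|X|(m^{0.3\beta}+ph))\le m^{1-\beta/2}$.

\paragraph{The embedding.} Let $\rho=m^{0.07}/|Y|$, and note that $\rho p\le1$. For a node $x$, let $n_x$ be the number of positions of $X'$ in its subtree. We hand each node $x$ an induced subgraph of $G$ with exactly $n_x$ vertices, at most $\rho n_x$ of them marked. The root receives $G$. At a leaf, the available positions form a clique, and we embed arbitrarily.

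Let $x$ be an inner node with children $x_1$ and $x_2$. All positions of $x$ lie in $Y\subseteq X'$, so $n_x=n_{x_1}+n_{x_2}+2p$. Order the graph of $x$ as above, and regard the order as cyclic. Split it into two arcs with $n_{x_1}+p$ and $n_{x_2}+p$ vertices.

Rotating the arcs by one step changes the number of marked vertices in each by at most one. By averaging over all rotations, we can therefore choose the arcs so that the $i$-th has fewer than $\rho(n_{x_i}+p)+1\le\rho n_{x_i}+2$ marked vertices, for both $i=1$ and $i=2$.

Every edge between the arcs leaves one of two prefixes of the order. So some set of at most $2\omega$ vertices meets all these edges. From each arc remove exactly $p$ vertices: those in this set, two further marked vertices (or all that remain, if there are fewer), and arbitrary others. Place the removed vertices on the $2p$ positions of $x$, which are adjacent to all other positions in the subtree of $x$. What remains of the $i$-th arc has $n_{x_i}$ vertices, at most $\rho n_{x_i}$ of them marked, and it has no edge to the remainder of the other arc. Hand it to $x_i$.

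For a node $x$ of depth $h_0$ we have $n_x\le2|X|2^{-h_0}$, and so
\[
\rho n_x\le6m^{-0.005+0.1\beta}<1 .
\]
Thus no marked vertex reaches depth $h_0$, and all marked vertices are placed in $P$.\hfill$\square$

\end{document}
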